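# Scattering in the energy space for the three-dimensional Gross–Pitaevskii equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every solution of the Gross–Pitaevskii equation on $\mathbb R^3$ with sufficiently small energy scatters. No symmetry, localization or additional regularity is assumed. At arbitrary energy, we prove that a solution scatters if and only if its density tends to $1$ in $L^3$, and that the wave operator is a homeomorphism from $H^1$ onto an open subset of the energy space.

## 1. Introduction

We consider
$$i\psi_t+\Delta\psi=(|\psi|^2-1)\psi,\qquad \psi=1+u,\quad u=u_1+iu_2:\mathbb R^{1+3}\to\mathbb C. \tag{1.1}$$
Put $q=|\psi|^2-1$ and $E(u)=\|\nabla u\|_2^2+\frac12\|q\|_2^2$. The energy space is $\mathcal E=\{u\in\dot H^1:q\in L^2\}$, with
$$\operatorname{dist}(u,\tilde u)^2=\|\nabla(u-\tilde u)\|_2^2+\tfrac12\|q-\tilde q\|_2^2.$$
Gérard [Gé] proved that every datum in $\mathcal E$ has a unique solution in $C(\mathbb R;\mathcal E)$. The flow conserves $E$ and is Lipschitz on bounded sets over bounded time intervals. "Solution" always refers to this class.

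Write $D=-i\nabla$, $\langle\xi\rangle=\sqrt{2+|\xi|^2}$, $\|f\|_{H^1}=\|\langle D\rangle f\|_2$, and
$$U=|D|\langle D\rangle^{-1},\qquad H=|D|\langle D\rangle,\qquad L=i\partial_t-H.$$
The linearization of (1.1) is $L(u_1+iUu_2)=0$. We say that $u$ **scatters to** $z_+\in H^1$ if, with $z=e^{-itH}z_+$,
$$\|\nabla u-\nabla(\operatorname{Re}z+iU^{-1}\operatorname{Im}z)\|_2+\|q-2\operatorname{Re}z\|_2\to0\qquad(t\to+\infty). \tag{1.2}$$

Gustafson, Nakanishi and Tsai [GNT2] use the map $M=M(u)=u_1+iUu_2+\langle D\rangle^{-2}|u|^2$. It satisfies
$$\begin{gathered}
\operatorname{Re}M=U^2u_1+\langle D\rangle^{-2}q,\qquad q=2\operatorname{Re}M+U^2|u|^2,\\
\nabla u=\nabla(\operatorname{Re}M+iU^{-1}\operatorname{Im}M)-\nabla\langle D\rangle^{-2}|u|^2,\qquad E(u)=\|M\|_{H^1}^2+\tfrac12\|U|u|^2\|_2^2.
\end{gathered}\tag{1.3}$$
By these identities, (1.2) is equivalent to their formulation:
$$\|M(u(t))-e^{-itH}z_+\|_{H^1}\to0\quad\text{and}\quad E(u)=\|z_+\|_{H^1}^2. \tag{1.4}$$

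### Previous results

The infimum $E_0$ of the energies of nonconstant traveling waves is positive [BGS]. Conjecture 1.4 of [GNT2] asserts that every solution with $E(u)<E_0$ scatters, and that $u(0)\mapsto z_+$ is a homeomorphism between the corresponding balls of $\mathcal E$ and $H^1$. Small energy scattering holds in dimension four [GNT1]. In dimension three, the best results known to us are the following.

* Small data in a weighted space scatter. Every $z_+\in H^1$ is the final state of at least one solution. These are Theorems 1.1 and 1.2 of [GNT2]. The second is proved by compactness and gives neither uniqueness nor continuity.
* Guo, Hani and Nakanishi [GHN] proved scattering when the datum and one angular derivative have small energy. This includes small radial data.
* Nakanishi and Yamamoto [NY] obtained uniqueness, in an auxiliary class, for randomized final states.

### New results

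**Theorem 1.1.** There is $E_*>0$ such that every solution with $E(u)<E_*$ scatters. The map $u(0)\mapsto z_+$ is a homeomorphism between the open balls of radius $E_*^{1/2}$ about $0$ in $\mathcal E$ and in $H^1$.

This follows from two results without a smallness assumption.

**Theorem 1.2.** For every $E_1>0$ there is $\varepsilon(E_1)>0$ such that the following are equivalent for solutions with $E(u)\le E_1$:

1. $u$ scatters;
2. $\||\psi(t)|^2-1\|_{3}\to0$ as $t\to+\infty$;
3. $\limsup_{t\to+\infty}\||\psi(t)|^2-1\|_3<\varepsilon(E_1)$.

**Theorem 1.3.** For every $z_+\in H^1$, exactly one solution scatters to $z_+$. The set $\mathcal S\subset\mathcal E$ of data of scattering solutions is open, and $u(0)\mapsto z_+$ is a locally bi-Lipschitz homeomorphism from $\mathcal S$ onto $H^1$.

The same statements hold as $t\to-\infty$. Thus the conjecture is true at small energy, and its second assertion follows from its first. We do not prove that one can take $E_*=E_0$. By Theorem 1.2, that remaining question is equivalent to decay of $\|q(t)\|_3$ below $E_0$.

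### Method

We estimate the quadratic resonances by a trilinear restriction inequality with exponent below $1$. Bejenaru [Be] proved such inequalities for curved hypersurfaces; see also [BC]. Bejenaru, Borges and Chan [BBC] recently transferred them to $V^2$ and proved small data scattering in $\dot H^{-1/2}(\mathbb R^3)$ for the Schrödinger equation with nonlinearity $c_1u^2+c_2\bar u^2$. We need a version that is uniform over a family of surfaces, and prove it in Section 3.

There are three further difficulties.

* Low-frequency sound waves are controlled only in $L^2$, and the estimate for their action on a higher frequency has no decay as their frequency tends to zero. We sum these interactions by showing that the sets of frequencies resonant with different group velocities have small intersections (Section 4).
* The function $u$ itself is only in $\dot H^1$. We construct a normal form in which every nonlinear term contains two factors from $(q,\nabla u)$ (Section 5).
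* At large energy the sound waves need not be small. We show that their action becomes small after dividing time into a bounded number of intervals (Section 6).

## 2. Function spaces

The profile of $f:\mathbb R\to L^2$ is $f^\sharp(t)=e^{itH}f(t)$. Its Fourier transform is assumed right-continuous in $t$ for almost every $\xi$. Set
$$\|f\|_{V^p}=\sup_t\|f(t)\|_2+\sup_{t_0<\dots<t_N}\Big(\sum_i\|f^\sharp(t_{i+1})-f^\sharp(t_i)\|_2^p\Big)^{1/p}.$$
Let $N_f(\xi)$ be the supremum norm plus the $2$-variation of the scalar function $t\mapsto\widehat{f^\sharp}(t,\xi)$. Define
$$\|f\|_Y=\|N_f\|_{L^2},\qquad \|f\|_X^2=\|f\|_Y^2+\|1_{|D|\le2}|D|^{-3/2}Lf\|_{L^2_{t,x}}^2.$$
The space $Y$ is a continuous analogue of the one in [HTT]. Norms on an interval $I$ are computed after extending the profile as a constant on each side of $I$. We write $P_G=1_G(D)$.

We have $Y\subset V^2\subset V^p$ for $p\ge2$. Bounded Fourier multipliers act boundedly on $X$ and $Y$, and the squares of both norms are additive over disjoint frequency sets. Cutoffs to time intervals are bounded on $Y$. We use four further facts.

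**Duality.** For $\mathcal N\in L^1(I;L^2)$ and $t_0\in I$, let $\mathcal D\mathcal N=-i\int_{t_0}^te^{-i(t-s)H}\mathcal N(s)\,ds$. Then
$$\|\mathcal D\mathcal N\|_{Y(I)}\lesssim\sup_{\|h\|_Y\le1}\Big|\int_I\!\int\mathcal N\bar h\Big|\lesssim\|\mathcal N\|_{L^1L^2}. \tag{2.1}$$
To see this, linearize the variation at each $\xi$, using times from a finite set. This produces test profiles $\sum_ic_i(\xi)1_{[t_i(\xi),t_{i+1}(\xi))}$, for which $N_h^2\lesssim\sum_i|c_i|^2$. One may take $h$ with compact time support and compact frequency support away from $0$.

**Step waves.** A step wave is a finite sum $f=\sum_i1_{I_i}(t)e^{-itH}f_i$ over disjoint intervals. Put $[f]=(\sum_i\|f_i\|_2^2)^{1/2}$, so that $\|f\|_{V^2}\lesssim[f]$. If $\|f\|_{V^p}\le1$, then $f=\sum_{l\ge0}f^l$, where
$$f^l\text{ has }O(2^l)\text{ steps},\qquad\|f^l\|_{L^\infty L^2}\lesssim2^{-l/p},\qquad|\widehat{f^l}|\le2N_f. \tag{2.2}$$
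Indeed, sample the profile each time it has moved by $2^{-l/p}$, and take differences of successive approximations [KT, HHK].

**Strichartz estimates.** If $2/q_0+3/r_0=3/2$ and $2\le p<q_0$, then
$$\|f\|_{L^{q_0}L^{r_0}}\lesssim\|U^{\frac14-\frac1{2r_0}}f\|_{V^p}. \tag{2.3}$$
For free waves this is proved in [GNT1], and (2.2) gives the general case. In $L^4L^3$ the gain is $U^{1/12}$.

**Modulations.** Fix $\chi$ with $\hat\chi\in C_c^\infty(-1,1)$ equal to $1$ near $0$. Let $\Pi_{<d}$ convolve the profile in time with $d\chi(d\,\cdot)$, and let $\Pi_{\ge d}=1-\Pi_{<d}$. These operators are bounded on all the spaces above. For a step wave $f$, the function $\Pi_{<d}f$ is an average of step waves with the same data $f_i$. Estimating differences of time translates of the profile gives
$$\|\Pi_{\ge d}f\|_{L^2_{t,x}}\lesssim\min\big(d^{-1/2}\|f\|_{V^2},\ d^{-1}\|Lf\|_{L^2_{t,x}}\big). \tag{2.4}$$

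## 3. A uniform trilinear restriction estimate

**Theorem 3.1.** For every $C_1\ge1$ there are $\theta\in(0,\frac14]$, $\rho_0>0$ and $C$ with the following property. For $j=1,2,3$, let $\Phi_j$ be a real function on $B(z_j,1/C_1)\subset\mathbb R^4$ with $\Phi_j(z_j)=0$ and $\|\Phi_j\|_{C^4}\le C_1$. Suppose that
$$|\nabla\Phi_1(z_1)\wedge\nabla\Phi_2(z_2)\wedge\nabla\Phi_3(z_3)|\ge1/C_1,\qquad|\partial_e^2\Phi_j(z_j)|\ge1/C_1\quad(j=1,2,3),$$
where $e$ is a unit vector orthogonal to the three gradients. Let $\sigma_j$ be surface measure on $\{\Phi_j=0\}$. Then, for $f_j$ supported in $B(z_j,\rho_0)$,
$$\Big\|\prod_{j=1}^3(f_j\sigma_j)^\vee\Big\|_{L^{1-\theta}(\mathbb R^4)}\le C\prod_{j=1}^3\|f_j\|_{L^2(\sigma_j)}.$$

The proof combines the induction on scales of [BCT], a broad–narrow argument as in [BG], and the $\epsilon$-removal argument of [Ta]. Its input is Zhang's multilinear Kakeya theorem [Zh, Theorem 1.4], which we now state.

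Split the coordinates of $\mathbb R^4$ into $N$ groups of sizes $k_j$. Let $\mathbb T_j$ consist of unit neighborhoods of $k_j$-planes making a sufficiently small angle with the $j$th coordinate plane. Then, for $c_T\ge0$,
$$\int\prod_j\Big(\sum_{T\in\mathbb T_j}c_T1_T\Big)^{\frac1{N-1}}\lesssim\prod_j\Big(\sum_{T\in\mathbb T_j}c_T\Big)^{\frac1{N-1}}. \tag{3.1}$$
By enlarging one family, this also holds for three families of lines.

For $\rho\ge1$ define
$$\mathfrak m_\rho F(x)=\int|F(y)|^2(1+|x-y|/\rho)^{-10}dy.$$
Let $F=\sum_\tau F_\tau$ be a smooth frequency decomposition into lattice cubes of side $1/\rho$. We use the standard local orthogonality inequalities
$$\mathfrak m_\rho\Big(\sum_{\tau\in\mathcal T}F_\tau\Big)\lesssim\sum_{\tau\in\mathcal T}\mathfrak m_\rho F_\tau,\qquad\sum_\tau\mathfrak m_RF_\tau\lesssim\mathfrak m_RF\quad(R\ge\rho), \tag{3.2}$$
where $\mathcal T$ is any set of cubes.

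**Lemma 3.2.** Let $N\in\{3,4\}$ and $k_1+\dots+k_N\le4$. Let $\Psi_j:B(z_j,1/C_1)\to\mathbb R^{k_j}$ satisfy $\|\Psi_j\|_{C^2}\le C_1$. Assume that the wedge product of the gradients of all their components, at the points $z_j$, has size at least $1/C_1$. Suppose that $\hat F_j$ is supported in $\{|\Psi_j|\lesssim1/R\}$ and in a sufficiently small ball about $z_j$, of radius depending on $C_1$. Put
$$\mathcal M_\rho=\prod_j(\rho^{-k_j}\mathfrak m_\rho F_j)^{1/(N-1)}.$$
Then, for $1\le\rho\le R$ and $\epsilon>0$,
$$\rho^{-4}\int_{B(x_0,R)}\mathcal M_\rho\lesssim_\epsilon R^\epsilon\mathcal M_R(x_0).$$

*Proof.* First suppose that $R\le\rho^2$. Each $F_{j,\tau}$ has Fourier support in a box with $k_j$ normal sides of length $O(1/R)$ and remaining sides $O(1/\rho)$. Tile space by slabs $T$ of thickness $\rho$ parallel to these normal directions, and set
$$c_T=\sup_{T\cap B(x_0,R)}\rho^{-k_j}\mathfrak m_\rho F_{j,\tau}.$$
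Bernstein's inequality on the dual boxes gives, for every $y$,
$$\sum_T\sup_{T\cap B(x_0,R)}|F_{j,\tau}(\cdot-y)|^2\lesssim\rho^{k_j-4}R^{-k_j}\mathfrak m_RF_{j,\tau}(x_0-y).$$
Integrating against $\rho^{-k_j}(1+|y|/\rho)^{-10}$ gives $\sum_Tc_T\lesssim R^{-k_j}\mathfrak m_RF_{j,\tau}(x_0)$. Now (3.2), together with (3.1) after a dilation and a linear change of bounded distortion, proves the claim without $R^\epsilon$.

The function $\mathcal M_\rho$ is comparable to a constant on each $\rho$-ball, and $\mathcal M_1\sim\mathcal M_2$. The general case therefore follows by $O(\log\log(10+R))$ iterations. ∎

*Proof of Theorem 3.1.*

**Step 1: a local estimate.** Suppose that $\hat F_j$ is supported in $B(z_j,2\rho_0)\cap\{|\Phi_j|\lesssim1/R\}$ and that $\|F_j\|_2^2\le R$. We claim that, for some $p_0\in[\frac45,1)$,
$$|\{x\in B(x_0,3R):|F_1F_2F_3|>\delta\}|\lesssim_\epsilon R^\epsilon\delta^{-p_0}\qquad(\delta>0). \tag{3.3}$$
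Since $\|F_j\|_\infty\lesssim1$, we may assume $R^{-5}\le\delta\le1$. Put $K=\delta^{-c}$ with $c>0$ small. Decompose frequencies into cubes $\tau$ of side $1/K$, and cover the spatial ball by lattice cubes $B$ of side $K$ with centers $x_B$.

For a given $B$, put $a_j=K^{-1}\mathfrak m_KF_j(x_B)$ and $a_{j,\tau}=K^{-1}\mathfrak m_KF_{j,\tau}(x_B)$. Let $\tau_j$ maximize $a_{j,\tau}$, so that $a_{j,\tau_j}\gtrsim K^{-3}a_j$. Call $\tau$ significant for $j$ if $a_{j,\tau}\ge K^{-5}a_j$.

Let $n_{j,\tau}$ be the value of $\nabla\Phi_j$ at a point of $\operatorname{supp}\hat F_{j,\tau}$. Let $e'=e+O(\rho_0)$ be a unit vector orthogonal to the three vectors $n_{j,\tau_j}$. Fix a large constant $C_2$. Call $B$ *narrow* if, for some $j$, all significant $\tau$ satisfy $|n_{j,\tau}\cdot e'|\le C_2/K$. Otherwise call $B$ *broad*.

Suppose $B$ is narrow. Split the corresponding $F_j$ into its significant part $F_j'$ and the remainder $F_j''$. To $F_j'$ we can apply Lemma 3.2 at scales $1$ and $K$, with $k_j=2$ and $\Psi_j=(\Phi_j,\partial_{e'}\Phi_j)$. The required transversality follows from $|\partial_e^2\Phi_j|\gtrsim1$. For the remainder, (3.2) gives $K^{-1}\mathfrak m_KF_j''(x_B)\lesssim K^{-2}a_j$, and we apply the lemma with $k_j=1$. Thus
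$$\int_B|F_1F_2F_3|\lesssim K^{\epsilon-1/2}(a_1a_2a_3)^{1/2}.$$
Lemma 3.2 at scales $K$ and $R$ gives $\sum_B(a_1a_2a_3)^{1/2}\lesssim R^\epsilon$. The narrow cubes therefore contribute $O(R^{2\epsilon}K^{-1/2}\delta^{-1})$ to (3.3).

Suppose $B$ is broad. For each $j$ there is a significant $\tau$ such that the normals on the four supports $(j,\tau),(1,\tau_1),(2,\tau_2),(3,\tau_3)$ have determinant at least $1/K$ in absolute value. Lemma 3.2 with $N=4$ applies to such a quadruple at a cost $K^{O(1)}$. To check this, cut the supports into pieces of diameter $K^{-3}$, make the normals orthonormal by a linear map, and dilate by $K^2$ to bound the second derivatives. All norms and weights change by at most powers of $K$. If the transformed scale $R$ falls below $1$, the resulting bound is trivial.

Summing over the $K^{O(1)}$ quadruples gives
$$\sum_{B\text{ broad}}(a_j\,a_1a_2a_3)^{1/3}\lesssim K^CR^\epsilon\qquad(j=1,2,3).$$
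By Hölder, $\sum_{B\text{ broad}}(a_1a_2a_3)^{4/9}\lesssim K^CR^\epsilon$. Since $|F_j|^2\lesssim Ka_j$ on $B$, the broad cubes contribute $O(K^{C'}R^\epsilon\delta^{-8/9})$. Choosing $c$ small proves (3.3).

**Step 2: removing the loss.** Normalize $\|f_j\|_2=1$, and let $F_j=(f_j\sigma_j)^\vee$. Multiply $\sigma_j$ by a smooth cutoff to $B(z_j,3\rho_0/2)$ that equals $1$ on $B(z_j,\rho_0)$. Van der Corput's lemma in the direction $e$ gives $|\check\sigma_j(x)|\lesssim|x|^{-1/2}$, uniformly. By the Stein–Tomas argument [Gr], $\|F_j\|_6\lesssim1$.

Let $\delta\le1$, and let $\mathcal X$ be a maximal $1$-separated subset of $\{|F_1F_2F_3|>\delta\}$. Bernstein's inequality gives $\#\mathcal X\le R_0:=C\delta^{-2}$. Put $R_{i+1}=R_i^9$ and fix a large integer $k$. For each $x\in\mathcal X$ there is $i<k$ such that
$$\#(\mathcal X\cap B(x,R_{i+1}))\le R_0^{1/k}\,\#(\mathcal X\cap B(x,R_i)).$$
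Let $\mathcal X_i$ be a maximal $2R_i$-separated subset of the points with this property. A ball of radius $R_{i+1}/4$ contains at most $R_0^{1/k}$ points of $\mathcal X_i$. Indeed, their $R_i$-balls are disjoint, and we may apply the displayed inequality to the one containing the fewest points of $\mathcal X$.

Choose a Schwartz function $\phi$ with compact Fourier support and $|\phi|\ge1$ on $B(0,3)$. For $y\in\mathcal X_i$, put
$$T_yf_j=R_i^{-1/2}\phi((\cdot-y)/R_i)(f_j\sigma_j)^\vee.$$
Plancherel gives $\|T_y\|\lesssim1$. If $|y-y'|\ge R_{i+1}/4$, the Hilbert–Schmidt bound gives
$$\|T_yT_{y'}^*\|\lesssim R_i^3(|y-y'|/R_i)^{-1/2}\lesssim R_i^{-1}.$$
Hence $\sum_{y\in\mathcal X_i}\|T_yf_j\|_2^2\lesssim R_0^{1/k}$ by Schur's test. The balls $B(y,3R_i)$ cover the level set. By the homogeneous form of (3.3), and since $3p_0\ge2$,
$$|\{|F_1F_2F_3|>\delta\}|\lesssim R_k^\epsilon\delta^{-p_0}\sum_{i<k}\sum_{y\in\mathcal X_i}\prod_j\|T_yf_j\|_2^{p_0}\lesssim kR_k^\epsilon R_0^{1/k}\delta^{-p_0}.$$
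Take $k$ large and then $\epsilon$ small. The right side is $O(\delta^{-p_1})$ for some $p_1<1$. Since the product is bounded, the theorem follows. ∎

## 4. The quadratic estimate

Write $f^+=f$ and $f^-=\bar f$. For bounded symbols $m_0,m_1,m_2$ and any choice of signs, let
$$B(f_1,f_2)=Um_0(D)\big(m_1(D)f_1^\pm\cdot m_2(D)f_2^\pm\big).$$

**Proposition 4.1.** There is $\gamma>0$ such that, uniformly in $I$ and $\nu>0$,
$$\|P_{|\xi|<\nu}\mathcal DB(f_1,f_2)\|_{Y(I)}\lesssim\min(1,\nu)^{\gamma/2}\|f_1\|_{X(I)}\|f_2\|_{X(I)}.$$

The intermediate estimates in the proof will also be used in Section 6.

### 4.1. Reduction to resonant interactions

We estimate $\iint B(f_1,f_2)\bar h$. Decompose all three functions sharply into the annuli $\mu\le|\xi|<\frac54\mu$, where $\mu\in(\frac54)^{\mathbb Z}$. In a nonzero term, let $n$ be a factor with the smallest index $\mu$. The other factors $v,w$ have indices $\lambda\sim\lambda'$, both at least $\mu$. We suppress the $O(1)$ choices of $\lambda'$. Put
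$$\kappa=\min(1,\lambda),\qquad\Lambda=\max(\lambda,\lambda^{-1}).$$
Absorb the multipliers $m_j$ into the factors, and absorb $U/\kappa$ into the factor coming from $h$. Up to conjugation, the term is $\kappa T(n,v,w)$, where $T=\iint nv\bar w$ or $T=\iint n^\pm vw$.

The low-frequency factor satisfies
$$\|n\|_Y\le a,\qquad\|\Pi_{\ge d}n\|_{L^2}\lesssim a\Big(\frac{U(\mu)}{\kappa d}\Big)^{1/2}\quad(d\gtrsim\kappa\mu^2), \tag{4.1}$$
where
$$a=a_\mu=\begin{cases}C\|(f_j)_\mu\|_X&\text{if }n\text{ comes from }f_j,\\ C(U(\mu)/\kappa)^{1/2}\|h_\mu\|_Y&\text{if }n\text{ comes from }h.\end{cases} \tag{4.2}$$
This follows from (2.4). Its second bound is needed only for $f_j$ with $\mu<1$.

By Hölder in $L^2L^3\times L^4L^3\times L^4L^3$, Bernstein and (2.3), for $2\le p<4$,
$$\kappa|T(\Pi_{\ge d}n,v,w)|\lesssim a\kappa^{1/6}\Big(\frac{\kappa\mu U(\mu)}d\Big)^{1/2}\|v\|_{V^p}\|w\|_{V^p}. \tag{4.3}$$
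Let $d_0=c_0\kappa\lambda\mu$, with $c_0$ a small absolute constant, and define
$$T^{\rm res}(n,v,w)=T(\Pi_{<d_0}n,\Pi_{<d_0}v,\Pi_{<d_0}w).$$
If $v$ or $w$ has high modulation, place it in $L^2_{t,x}$, place the other in $L^4L^3$, and use $\|n\|_{L^4L^6}\lesssim a\mu^{1/2}U(\mu)^{1/12}$. Together with (4.3), this gives
$$\kappa|T-T^{\rm res}|\lesssim a\,U(\mu)^{1/12}\langle\lambda\rangle^{-1/2}\|v\|_Y\|w\|_Y. \tag{4.4}$$

On the support of $\hat n$ we have $H(\xi)\le\frac{25}{16}H(\mu)$. Thus the time frequency of $n^\pm vw$ for free waves has size $\gtrsim H(\lambda)\gg d_0$, and $T^{\rm res}=0$ for these signs. From now on $T=\iint nv\bar w$. Only frequencies with $|\Omega|\le3d_0$ contribute to $T^{\rm res}$, where
$$\Omega(\xi,\eta)=H(\xi+\eta)-H(\xi)-H(\eta).$$

### 4.2. Geometry

We use $H'(r)\sim\langle r\rangle$ and $H''(r)\sim U(r)$.

**Lemma 4.2.** Let $\xi,\eta$ lie in the annuli of indices $\mu\le\lambda$, and suppose $|\Omega(\xi,\eta)|\le5d_0$. Their angle $\vartheta$ satisfies $\vartheta\sim\kappa$ and $\vartheta\le2\pi/3$. Moreover,
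$$(\nabla H(\xi)-\nabla H(\eta))\wedge(\nabla H(\xi+\eta)-\nabla H(\eta))=\Theta\,\xi\wedge\eta,\qquad\Theta\gtrsim1.$$

*Proof.* Let $r_1,r_2,r_3$ be the lengths of $\xi,\eta,\xi+\eta$, and put $H_j=H(r_j)$. Then
$$H(r_1+r_2)-H_1-H_2\sim\kappa\lambda\mu,\qquad H(r_1+r_2)-H_3\sim\langle\lambda\rangle\mu\vartheta^2.$$
Hence $\vartheta\sim\kappa$. Since $H$ is concave as a function of $r^2$, we have $H(\sqrt{r_1^2+r_2^2})\le H_1+H_2$. If $\vartheta>2\pi/3$, then $r_3^2\le r_1^2+r_2^2-r_1r_2$. This would give $-\Omega\gtrsim\langle\lambda\rangle\mu$, a contradiction.

Put $b_j=H'(r_j)/r_j\sim1/U(r_j)$. Direct expansion gives
$$\Theta=b_1b_2b_3(b_1^{-1}+b_2^{-1}-b_3^{-1}).$$
Also $2b_j^{-1}=\sigma(H_j)$, where $\sigma(s)=s/\sqrt{1+s^2}$. Since $-\sigma''(s)=3s(1+s^2)^{-5/2}$,
$$\sigma(H_1)+\sigma(H_2)-\sigma(H_1+H_2)=-\int_0^{H_1}\!\!\int_0^{H_2}\sigma''(s+s')\,ds'\,ds\gtrsim U(\mu)\kappa^2.$$
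Replacing $H_1+H_2$ by $H_3$ changes this by $O(d_0\langle\lambda\rangle^{-6})=O(c_0U(\mu)\kappa^2)$. ∎

Fix $c_1\ll c_0$. Partition the $\lambda$-annulus into boxes $Q$ of radial width $\sim c_1\mu$ and angular diameter $\sim c_1\kappa\mu/\lambda$. Choose $\eta_Q\in Q$. A ball of radius $\mu$ contains $O(\kappa^{-2})$ of the points $\eta_Q$.

For a fixed $Q$, use coordinates $x=(x_1,x')$ in which $\eta_Q$ points along the first axis. Put $A=\operatorname{diag}(\mu,\kappa\mu,\kappa\mu)$ and
$$\varphi(y)=\frac{H(\eta_Q+Ay)-H(\eta_Q)-\nabla H(\eta_Q)\cdot Ay}{\kappa\mu^2},\qquad\rho_Q(\xi)=H(\xi)-\nabla H(\eta_Q)\cdot\xi.$$

For $\nu\lesssim\lambda$, consider the region where $|x|\sim\nu$, $|x'|\lesssim\kappa\nu$, and the angle of $x$ with the first axis is at most $3\pi/4$. There,
$$(\nu\langle\nu\rangle\kappa^2)^{-1}\big(H(x)-\sqrt2x_1\big)$$
is bounded, with all derivatives, as a function of $(x_1/\nu,x'/(\kappa\nu))$. This is immediate for $\nu\gtrsim1$. For $\nu\lesssim1$ it follows from
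$$H(x)-\sqrt2x_1=\frac{\sqrt2|x'|^2}{|x|+x_1}+\frac{|x|^3}{\langle x\rangle+\sqrt2}.$$

Suppose that $|\Omega(\xi,\eta)|\le5d_0$ for some $\eta\in Q$. Taking $\nu=\lambda$ shows that $\varphi$ is bounded in $C^4$ on a fixed-size neighborhood of the segment $[0,A^{-1}\xi]$. Taking $\nu=\mu$ shows that, on a fixed-size neighborhood of $A^{-1}\xi$,
$$\frac{\rho_Q(Ay)}{\kappa\lambda\mu}=-b_0y_1+\beta\Gamma(y),\qquad b_0\sim1,\quad\beta=\frac{\kappa\langle\mu\rangle}\lambda,\quad\|\Gamma\|_{C^4}\lesssim1. \tag{4.5}$$
Here $\Lambda^{-1}\le\beta\lesssim1$. Since $\Omega(Ay,\eta_Q+A\tilde y)=\kappa\mu^2(\varphi(y+\tilde y)-\varphi(\tilde y))-\rho_Q(Ay)$, we obtain, for all $\eta\in Q$,
$$|\Omega(\xi,\eta)-\Omega(\xi,\eta_Q)|\le d_0,\qquad|\Omega(\xi,\eta)+\rho_Q(\xi)|\lesssim\kappa\mu^2. \tag{4.6}$$

Define
$$G_Q=\{\mu\le|\xi|<\tfrac54\mu:|\Omega(\xi,\eta_Q)|\le4d_0\},\qquad Q'=Q+G_Q.$$
Lemma 4.2 applies throughout $G_Q\times Q$. Each $Q'$ lies within radial distance $O(\mu)$ and angular distance $O(\kappa\mu/\lambda)$ of $\eta_Q$, so the sets $Q'$ have bounded overlap. By (4.6),
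$$T^{\rm res}=\sum_QT_Q,\qquad T_Q(n,v,w)=T^{\rm res}(P_{G_Q}n,P_Qv,P_{Q'}w).$$
Finally, divide $G_Q$ into the rings
$$G_{Q,k}=\{\xi\in G_Q:k\le\rho_Q(\xi)/(\kappa\mu^2)<k+1\},\qquad k\in\mathbb Z,$$
and put $V_0=\kappa^2\mu^4/\lambda$.

### 4.3. Rings

**Lemma 4.3.** We have $|G_{Q,k}|\lesssim V_0$. There is an absolute $\theta\in(0,\frac14]$ such that step waves $n,v,w$ with frequencies in $G_{Q,k},Q,Q'$ satisfy
$$\kappa\int\Big|\int nv\bar w\,dx\Big|dt\lesssim\Lambda^{-1/4}([n][v][w])^{1-\theta}\Big(V_0^{-1/2}\|\hat n\|_{L^\infty L^1}\|v\|_{L^\infty L^2}\|w\|_{L^\infty L^2}\Big)^\theta.$$

*Proof.* Put $A_\beta=\operatorname{diag}(\beta\mu,\kappa\mu,\kappa\mu)$ and $\omega=\mu/(\lambda\beta)=U(\mu)/\kappa\lesssim1$. Then $V_0=\omega\det A_\beta$.

By (4.5), the first coordinate varies by $O(\beta\mu)$ on $G_{Q,k}$. Cut $Q$ and $Q'$ into $O(1/\beta)$ slabs of width $\beta\mu$ in that coordinate. Each slab interacts with $O(1)$ slabs of the other set. Fix an interacting pair. Parametrize the three frequencies by $\xi^j=\xi^j_0+A_\beta y$, with $|y|\lesssim1$, and set
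$$\Phi_1(\tau,y)=\omega\Big(\frac{\rho_Q(\xi^1)}{\kappa\mu^2}-k-\tau\Big),\qquad\Phi_j(\tau,y)=\varphi(A^{-1}(\xi^j-\eta_Q))-\tau\quad(j=2,3).$$
The relevant parts of their zero sets are bounded, and the $\Phi_j$ are uniformly $C^4$ near them. We check the hypotheses of Theorem 3.1 at any triple $(\xi^1,\xi^2,\xi^3)=(\xi,\eta,\xi+\eta)$.

We have $|\xi'|\sim\kappa\mu$, $\eta_1\sim\lambda$ and $|\eta'|\lesssim c_1\kappa\mu$. Lemma 4.2 therefore gives
$$|\nabla\Phi_1\wedge\nabla\Phi_2\wedge\nabla\Phi_3|\gtrsim\frac{\omega|A_\beta\xi\wedge A_\beta\eta|}{(\kappa\mu^2)^2}\gtrsim\frac{\omega\cdot\beta\kappa\mu^2\cdot\kappa\mu\lambda}{(\kappa\mu^2)^2}=1.$$
Let $e$ be a unit vector orthogonal to $\xi$ and $\eta$. Its first component is $O(\kappa\mu/\lambda)$, so $\kappa\mu A_\beta^{-1}e$ has length $\sim1$. Since $e$ is orthogonal to all three group velocities, this vector is the $y$-component of a common tangent vector of length $\sim1$. The second derivatives of $\Phi_1,\Phi_2,\Phi_3$ along that tangent vector are
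$$\omega\kappa b_1,\qquad\kappa b_2,\qquad\kappa b_3.$$
All three are comparable to $1$.

Subdivide the three surfaces into $O(1)$ pieces of diameter less than $\rho_0$. Only triples of pieces containing some $(\xi,\eta,\xi+\eta)$ contribute, and Theorem 3.1 applies to each of them.

On the first surface $dy\sim\omega\,d\sigma_1$, which also proves $|G_{Q,k}|\lesssim V_0$. On the other two, $dy\sim d\sigma_j$. In the physical variables
$$\big(-\kappa\mu^2t,\ A_\beta(x-t\nabla H(\eta_Q))\big),$$
free waves of unit $L^2$ norm are, up to unimodular factors, extensions of densities with norms comparable to $V_0^{1/2}$, $(\det A_\beta)^{1/2}$ and $(\det A_\beta)^{1/2}$. The Jacobian is $\kappa\mu^2\det A_\beta$. The total scaling factor for $\kappa\iint|nvw|$ is therefore
$$\kappa V_0^{1/2}/(\kappa\mu^2)=\Lambda^{-1/2}.$$

A step wave is bounded pointwise by $(\sum_i|e^{-itH}f_i|^2)^{1/2}$. Khintchine's inequality, with three independent families of signs, extends Theorem 3.1 to these square functions, as in [CH]. Combine this with
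$$\iint|nvw|\le\|nvw\|_\infty^\theta\iint|nvw|^{1-\theta}$$
and Bernstein's inequality. This gives the asserted estimate for one pair of slabs, with constant $\Lambda^{-1/2}$.

The quantities $[v]^2$ and $[w]^2$ are additive over slabs. By Hölder, summation costs at most $C\beta^{-\theta}\lesssim\Lambda^{1/4}$. ∎

The next lemma says that a given low-frequency wave can concentrate on only a few rings.

**Lemma 4.4.** For every $k$ and every $N\in L^2(\mathbb R^3)$,
$$\Big\|V_0^{-1/2}\int_{G_{Q,k}}|N|\Big\|_{\ell^{14}_Q}\lesssim(\Lambda(1+|k|))^C\|N\|_2.$$

*Proof.* Each entry is $O(\|N\|_2)$, and there are $O(\kappa^{-2}(\lambda/\mu)^3)$ boxes. We may thus assume $(1+|k|)\mu\le\frac12$.

On $G_{Q,k}$ we then have $\nabla H(\eta_Q)\cdot\xi\gtrsim\mu$. Hence this set is a union of circles about the first axis, on which $\xi_1\gtrsim\mu/\Lambda$ and $|\xi'|\gtrsim\mu/\Lambda$. On such a circle, for any unit vector $e$,
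$$e\cdot\xi=\alpha_0+\alpha_1\cos\phi,\qquad|\alpha_0|+|\alpha_1|\gtrsim\mu/\Lambda.$$
The fraction of the circle where $|e\cdot\xi|\le s$ is therefore $O((s\Lambda/\mu)^{1/2})$.

On $G_{Q,k}\cap G_{\tilde Q,k}$ we have $|(\nabla H(\eta_Q)-\nabla H(\eta_{\tilde Q}))\cdot\xi|\le\kappa\mu^2$. Also $|\nabla H(\eta_Q)-\nabla H(\eta_{\tilde Q})|\gtrsim\kappa|\eta_Q-\eta_{\tilde Q}|$. Consequently
$$V_0^{-1}|G_{Q,k}\cap G_{\tilde Q,k}|\lesssim\Lambda^{1/2}(1+|\eta_Q-\eta_{\tilde Q}|/\mu)^{-1/2}.$$
The rows and columns of this Gram matrix have $\ell^7$ norm $O(\Lambda^C)$. By Young's inequality for kernels, it maps $\ell^{14/13}$ to $\ell^{14}$ with the same bound. The $TT^*$ argument finishes the proof. ∎

**Proposition 4.5.** There are absolute constants $p\in(2,4)$, $r\in[\frac p{p-2},\infty)$ and $\gamma\in(0,\frac1{12}]$ with the following property. If $n$ satisfies (4.1), there are numbers $\alpha_Q$, independent of $v,w$, such that
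$$\kappa|T_Q(n,v,w)|\le\alpha_Q\|P_Qv\|_{V^p}\|P_{Q'}w\|_{V^p},\qquad\|\alpha_Q\|_{\ell^r_Q}\lesssim\Lambda^{-\gamma}a^{1-\gamma}\|n\|_Y^\gamma.$$

*Proof.* The operators $\Pi_{<d_0}$ preserve all relevant bounds, so we may absorb them into the functions. Normalize $a=1$. Let $v,w$ have frequencies in $Q,Q'$ and unit $V^p$ norms. Choose $p$ so that $\epsilon:=\frac12-\frac1p=\theta/48$.

Fix a large constant $K_0$. For dyadic $K\ge2$, let $n_K$ be the projection of $n$ to the rings with $K_0K/2<|k|\le K_0K$. Let $n_1$ correspond to $|k|\le K_0$. Put
$$s_{Q,K}=\max_{|k|\le K_0K}V_0^{-1/2}\int_{G_{Q,k}}N_n\lesssim1.$$
Decompose $n_K$ in $V^2$, and $v,w$ in $V^p$, by (2.2). Apply Lemma 4.3 to each ring, using $\min(s_{Q,K},2^{-l/2})\le s_{Q,K}^{1/2}2^{-l/4}$. We get
$$\kappa|T(n_K^l,v^m,w^{m'})|\lesssim K\Lambda^{-1/4}s_{Q,K}^{\theta/2}\,2^{(\epsilon-\theta/4)(l+m+m')}. \tag{4.7}$$
The same bound holds with $\Pi_{<d}n_K^l$ in place of $n_K^l$. In particular, all the time integrals below converge absolutely.

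We next obtain decay in $K$. Let $K\ge2$ and $n_K\ne0$. Since $|\rho_Q|\lesssim\kappa\lambda\mu$ on $G_Q$, this forces $\lambda/\mu\gtrsim K_0$. For step waves $\tilde n,\tilde v$ with frequencies in $G_Q$ and $Q\cup Q'$, we then have
$$\|\tilde n\tilde v\|_{L^2_{t,x}}\lesssim\mu(\kappa/\lambda)^{1/2}[\tilde n][\tilde v]. \tag{4.8}$$
Indeed, for free waves, Plancherel and Cauchy–Schwarz bound the squared constant by
$$\sup_{\tau,\xi_0}\int\delta(\tau-H(\xi)-H(\xi_0-\xi))\,d\xi,$$
with integration over the indicated supports. For $\xi=Ay$, the function $(H(\xi)+H(\xi_0-\xi))/(\kappa\lambda\mu)$ equals (4.5), plus a constant, plus an error $O(\mu/\lambda)$ in $C^2$. The gradient of (4.5) has size $\gtrsim1$: its transverse part has size $\sim\beta$, and its first component is $-b_0+O(\beta)$. Thus the integral is $O(\det A/(\kappa\lambda\mu))=O(\kappa\mu^2/\lambda)$. Summing squares over steps proves (4.8).

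Set $d=K\kappa\mu^2$. By (4.6), the interaction of $n_K,v,w$ vanishes when all three modulations are below $d$. Hence (2.4) and (4.8) give
$$\kappa|T(\Pi_{<d}n_K^l,v^m,w^{m'})|\lesssim K^{-1/2}2^{\epsilon(m+m')}.$$
Take the geometric mean of this bound and (4.7), with weights $\frac56$ and $\frac16$. The result is summable in $l,m,m'$, and yields
$$\kappa|T(\Pi_{<d}n_K,v,w)|\lesssim K^{-1/4}.$$
By (4.3), the contribution of $\Pi_{\ge d}n_K$ is $O(K^{-1/2})$. Combining these bounds with the sum of (4.7), we obtain for every $K$
$$\kappa|T(n_K,v,w)|\lesssim\min\big(K^{-1/4},K\Lambda^{-1/4}s_{Q,K}^{\theta/2}\big)\lesssim K^{-1/8}\Lambda^{-1/40}s_{Q,K}^\gamma,$$
provided $\gamma\le\theta/20$.

Take $r=14/\gamma$. Lemma 4.4 gives $\|s_{Q,K}^\gamma\|_{\ell^r_Q}\lesssim(\Lambda K)^{C\gamma}\|n\|_Y^\gamma$. For $\gamma$ small, summation in $K$ proves the proposition. ∎

### 4.4. Summation over the low frequency

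Proposition 4.5 has no decay as $\mu\to0$. The fact that $r$ is finite is nevertheless enough.

**Lemma 4.6.** Let $s=r/(r-1)\in(1,2)$. For fixed $\lambda$,
$$\sum_{\mu\le\lambda}\Big(\sum_Q\|P_Qv\|_Y^s\|P_{Q'}w\|_Y^s\Big)^{2/s}\lesssim\|v\|_Y^2\|w\|_Y^2.$$

*Proof.* Normalize both norms, and let $\pi=\frac12(N_v^2+N_w^2)\,d\xi$, a probability measure. For each $\mu$, group the boxes according to the lattice cube of side $c_1\mu$ containing $\eta_Q$. For each group, put $\Sigma=\bigcup Q$ and $\Sigma'=\bigcup Q'$. By Cauchy–Schwarz and bounded overlap, the sum of $\|P_Qv\|_Y\|P_{Q'}w\|_Y$ over the group is $O((\pi(\Sigma)\pi(\Sigma'))^{1/2})$.

We have $|x-y|\sim\mu$ on $\Sigma\times\Sigma'$. Choose boundedly overlapping balls $B_\Sigma$ of radius $C\mu$ containing $\overline B(x,|x-y|)$ for all such pairs. Since $\sum_\Sigma\pi(B_\Sigma)^s\lesssim1$, Hölder gives
$$\Big(\sum_\Sigma(\pi(\Sigma)\pi(\Sigma'))^{s/2}\Big)^{2/s}\lesssim\sum_\Sigma\pi(\Sigma)\pi(\Sigma')\pi(B_\Sigma)^{s-2}.$$
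The sum of the right side over $\mu$ is at most a constant times
$$\iint\pi\big(\overline B(x,|x-y|)\big)^{s-2}d\pi(y)\,d\pi(x)\le\int_0^1t^{s-2}dt<\infty.$$
Here we used $\pi\{y:\pi(\overline B(x,|x-y|))\le t\}\le t$. ∎

*Proof of Proposition 4.1.* Let $n_\mu$ denote the low-frequency factor of index $\mu$. Proposition 4.5, Lemma 4.6 and Hölder give, for fixed $\lambda$,
$$\sum_\mu\kappa|T^{\rm res}|\lesssim\Lambda^{-\gamma}\|a_\mu\|_{\ell^2}^{1-\gamma}\big\|\|n_\mu\|_Y\big\|_{\ell^2}^\gamma\|v\|_Y\|w\|_Y. \tag{4.9}$$
Adding (4.4), we obtain
$$\sum_\mu\kappa|T|\lesssim\Lambda^{-\gamma}\|a_\mu\|_{\ell^2}\|v\|_Y\|w\|_Y. \tag{4.10}$$
This is summable in $\lambda$.

Suppose $h$ has frequencies below $\nu\le1$. If it is a high-frequency factor, then $\lambda\lesssim\nu$. If it is the low-frequency factor, (4.2) gives $a_\mu\lesssim(\nu\Lambda)^{\gamma/2}\|h_\mu\|_Y$. In both cases the sum gains $\nu^{\gamma/2}$. Apply (2.1). ∎

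## 5. A normal form

Let $u$ be a solution, and put $g=(q,\nabla u,\nabla\bar u)$. Then $\|g\|_2^2\sim E(u)$. Since
$$(i\partial_t+\Delta)\nabla u\in L^\infty(L^2+L^{6/5}),$$
the function $\nabla u$ belongs locally in time to all admissible Strichartz spaces. By Sobolev embedding, $g\in L^{8/3}_{\rm loc}L^4$. These bounds justify the following calculations by spatial mollification.

The current $j=\operatorname{Im}(\bar\psi\nabla\psi)$ satisfies
$$q_t=-2\nabla\cdot j,\qquad\partial_tj_k=\tfrac12\partial_k\Delta q-\partial_k(q+\tfrac12q^2)-2\partial_l\operatorname{Re}(\partial_k\bar\psi\,\partial_l\psi).$$
Therefore, as in Lighthill's acoustic analogy,
$$L\big(\tfrac12q+iU\Delta^{-1}\nabla\cdot j\big)=U\big(\tfrac12q^2+2\Delta^{-1}\partial_k\partial_l\operatorname{Re}(\partial_k\bar\psi\,\partial_l\psi)\big). \tag{5.1}$$

Next put $f=q\psi$. Using $i\psi_t=-\Delta\psi+f$ and $iq_t=\Delta q-2\bar\psi\Delta\psi-2|\nabla\psi|^2$, we find
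$$if_t=\Delta f-2\Delta\psi+\mathcal R,\qquad\mathcal R=-4\nabla\cdot(q\nabla\psi)+2\bar\psi\,\nabla\psi\cdot\nabla\psi+q^2\psi.$$
Since $HU=-\Delta$ and $U(2-\Delta)=H$, it follows that
$$L\big(Uu+\tfrac12(1-U)f\big)=\tfrac12(1-U)\mathcal R. \tag{5.2}$$

We use (5.1) at low frequencies and (5.2) at high frequencies. Let $P$ have a radial $C_c^\infty$ symbol equal to $1$ on the unit ball, and define
$$Z=\langle D\rangle\Big\{P\big(\tfrac12q+iU\Delta^{-1}\nabla\cdot j\big)+(1-P)\big(Uu+\tfrac12(1-U)f\big)\Big\}.$$
By (1.3),
$$\begin{aligned}\langle D\rangle^{-1}Z-M(u)={}&P\big(\tfrac12U^2|u|^2+iU\Delta^{-1}\nabla\cdot\operatorname{Im}(\bar u\nabla u)\big)\\&+\tfrac12(1-P)(1-U)\big(qu-U|u|^2\big).\end{aligned}$$

Below, $m$ denotes various fixed Mikhlin multipliers, smooth away from $0$. We suppress components, finite sums and complex conjugations. Since $1-U=2\langle D\rangle^{-2}(1+U)^{-1}$, the preceding identities and (1.3) give
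$$Z=\langle D\rangle M(u)+\langle D\rangle^{-1}m(ug), \tag{5.3}$$
$$Z=mg+\langle D\rangle^{-1}m(ug),\qquad g=mZ+\mathfrak e,\quad\mathfrak e=\langle D\rangle^{-1}m(ug), \tag{5.4}$$
$$LZ=Um(gg)+\langle D\rangle^{-1}(1-P)m(ugg). \tag{5.5}$$
In particular, $Z\in C(\mathbb R;L^2)$, its $L^2$ norm is bounded in terms of $E(u)$, and $LZ\in L^1_{\rm loc}L^2$. Sobolev embedding also gives
$$\|1_{|D|\le2}|D|^{-3/2}LZ\|_{L^2_{t,x}}\lesssim(1+\|u\|_{L^\infty L^6})\|g\|_{L^4L^3}^2. \tag{5.6}$$
Thus $\|Z\|_{X(I)}$ and $\|Z\|_{Y(I)}$ are finite for compact $I$ and continuous in its endpoints.

For $2\le r_0\le4$, Hölder and Sobolev give
$$\begin{aligned}\|\langle D\rangle^{-1}m(ug)\|_{r_0}&\lesssim\|u\|_{L^4+L^\infty}\|g\|_{r_0},\\ \|\langle D\rangle^{-1}m(ug)\|_2&\lesssim\|u\|_6\|g\|_{L^2+L^3}.\end{aligned} \tag{5.7}$$
Note that $L^6\subset L^4+L^\infty$. When $\|u\|_{L^4+L^\infty}$ is small, (5.4) shows that $g$ and $Z$ have comparable norms in $L^{r_0}$ and in $L^2+L^3$.

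Substituting $g=mZ+\mathfrak e$ in (5.5), we obtain
$$LZ=B(Z,Z)+\mathcal C,\qquad\mathcal C=m(\mathfrak e\,g)+m(\mathfrak e\,mZ)+\langle D\rangle^{-1}m(ugg), \tag{5.8}$$
where $B$ is a finite sum of operators from Section 4. Put
$$S=L^3L^{18/5}\cap L^4L^3,\qquad\mathcal W=L^\infty L^6+L^\infty L^4+L^4L^\infty.$$
Then
$$\Big|\iint\mathcal C\bar h\Big|\lesssim\|u\|_{\mathcal W}\|g\|_S(\|g\|_S+\|Z\|_S)\|h\|_Y. \tag{5.9}$$
For $u\in L^\infty L^6$, put the other three factors in $L^3L^{18/5}$. For $u\in L^\infty L^4$, do the same and use the factor $\langle D\rangle^{-1}$ present in every term. For $u\in L^4L^\infty$, put the other factors in $L^4L^3$. These are multilinear estimates, so they also apply to differences.

## 6. Bounds for solutions that do not concentrate

**Proposition 6.1.** For every $E_1$ there are $\varepsilon_1>0$ and $R<\infty$ such that, on any interval $I$,
$$E(u)\le E_1,\quad\sup_{t\in I}\|u(t)\|_{L^4+L^\infty}\le\varepsilon_1\quad\Longrightarrow\quad\|Z\|_{Y(I)}\le R.$$

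*Proof.* Constants may depend on $E_1$, but depend on $R$ only where indicated. By continuity, it suffices to take $I=[t_0,t_1]$ and improve the bound $\|Z\|_{Y(I)}\le2R$ to $R$. Under this assumption, $\|Z\|_{X(I)}+\|g\|_{S(I)}\lesssim_R1$.

We choose parameters in the order $R,\Lambda_0,\mu_0,\varepsilon_1$. We write $o(1)$ for quantities tending to zero with $\varepsilon_1$, uniformly in $u$ and $I$, when the other parameters are fixed. Let $\|h\|_Y\lesssim1$, with $h$ supported in $I$.

**Step 1: the cubic terms.** Use smooth frequency cutoffs in this step. By (5.4), Bernstein and (2.3), for $\nu\le1$,
$$\|u_{\le\nu}\|_{L^4L^\infty}\lesssim\sum_{\mu\lesssim\nu}\big(\|Z_\mu\|_{L^4L^3}+\mu^{1/2}\|ug\|_{L^4L^2}\big)\lesssim_R\nu^{1/12}.$$
For fixed $\nu$, the function $u_{>\nu}$ is bounded in $L^2$ and small in $L^4+L^\infty$. Hence $\|u_{>\nu}\|_{L^\infty L^4}=o(1)$. It follows that $\|u\|_{\mathcal W}=o(1)$, and so $\iint\mathcal C\bar h=o(1)$.

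Let $F=e^{-i(t-t_0)H}Z(t_0)$. Then $\|F\|_X\lesssim1$, independently of $R$. By Proposition 4.1,
$$\|P_{|\xi|<2\mu_0}(Z-F)\|_{Y(I)}\lesssim_R\mu_0^{\gamma/2}+o(1). \tag{6.1}$$

**Step 2: the quadratic terms.** Decompose $\iint B(Z,Z)\bar h$ as in Section 4.1.

(a) By (4.10), the terms with $\Lambda>\Lambda_0$ contribute $O_R(\Lambda_0^{-\gamma})$.

(b) The finitely many terms with $\Lambda\le\Lambda_0$ and $\mu\ge\mu_0$ are $o(1)$. To prove this, replace $Z$ by $1_IZ$. For every fixed $\phi\in L^2(\mathbb R^3)$,
$$\|\phi*(1_IZ)\|_{L^\infty_{t,x}}=o(1).$$
For $g$ in place of $Z$ and $\phi\in C_c^\infty$, this follows directly from the hypothesis. Density, (5.4) and (5.7) give the general statement.

This property is preserved by fixed bounded Fourier multipliers and, by dominated convergence, by $\Pi_{<d_0}$. Thus each frequency-localized factor coming from $1_IZ$ is $o(1)$ in $L^\infty_{t,x}$. Interpolation with $L^{10/3}_{t,x}$ shows that it is $o(1)$ in $L^4_{t,x}$. Hölder in $L^2\times L^4\times L^4$, with the high-modulation factor in $L^2$, now gives $T-T^{\rm res}=o(1)$.

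The term $T^{\rm res}$ is a finite sum over the triples of pieces in the proof of Lemma 4.3. For each triple, that proof and (2.2) give
$$\iint|nvw|^{1-\theta/2}\le\sum_{l,m,m'}\iint|n^lv^mw^{m'}|^{1-\theta/2}\lesssim\sum_{l,m,m'}2^{-\theta(l+m+m')/4}\lesssim1,$$
with constants depending on the fixed parameters. Since $\|nvw\|_\infty=o(1)$, we get $T^{\rm res}=o(1)$.

(c) Consider $\Lambda\le\Lambda_0$ and $\mu<\mu_0$. If the low-frequency factor comes from $h$, then (4.2) and (4.10) give $O_R((\mu_0\Lambda_0)^{1/2})$. Otherwise, split that factor according to $Z=F+(Z-F)$. By (4.4), (4.9) and (6.1), the contribution of $Z-F$ is
$$O_R(\mu_0^{1/13}+\mu_0^{\gamma^2/2})+o(1).$$

Let $\mathcal L(Z,h)$ be the sum of the remaining terms, whose low-frequency factor comes from $F$. For any $R$, we can choose $\Lambda_0,\mu_0,\varepsilon_1$ so that
$$\Big|\iint LZ\,\bar h-\mathcal L(Z,h)\Big|\le1. \tag{6.2}$$

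**Step 3: the remaining linear term.** The real-bilinear form $\mathcal L$ is local in time. For an interval $I'\subset I$, define
$$\ell(I')=\sup\{|\mathcal L(1_{I'}f,h)|:\|f\|_Y,\|h\|_Y\le1\}.$$
By Bernstein, the time integrand of $\mathcal L$ is a bounded form on $L^2\times L^2$. Thus $\ell$ is continuous in the endpoints. We claim that disjoint intervals $I_1,\dots,I_J$ satisfy
$$\sum_j\ell(I_j)\lesssim J\mu_0^{1/13}+J^{1-1/r}, \tag{6.3}$$
with a constant independent of $R,\Lambda_0,\mu_0$.

The first term accounts for (4.4). For the resonant part, fix $\lambda,\mu,Q$. Let $\alpha_Q(I_j)$ be the best constant in the first inequality of Proposition 4.5 for $v,w$ supported in $I_j$. Choose normalized near-extremizers $v_j,w_j$, with phases making $T_Q(n,v_j,w_j)\ge0$.

Apply that proposition to $\sum_j\epsilon_jc_jv_j$ and $\sum_j\epsilon_jc_jw_j$, where the $\epsilon_j$ are independent random signs and $c_j\ge0$. Both sums have $V^p$ norm $O(\|c\|_{\ell^p})$. Averaging removes the cross terms and gives
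$$\sum_jc_j^2\alpha_Q(I_j)\lesssim\alpha_Q\|c\|_{\ell^p}^2.$$
Since $r\ge p/(p-2)$, duality yields $\sum_j\alpha_Q(I_j)^r\lesssim\alpha_Q^r$.

By Lemma 4.6 and Hölder, the resonant contribution to (6.3) for fixed $\lambda$ is at most a constant times
$$\sum_j\Big(\sum_\mu\|\alpha_Q(I_j)\|_{\ell^r_Q}^2\Big)^{1/2}\lesssim J^{1-1/r}\Big(\sum_\mu\|\alpha_Q\|_{\ell^r_Q}^2\Big)^{1/2}\lesssim J^{1-1/r}\Lambda^{-\gamma}.$$
Summing in $\lambda$ proves (6.3).

Fix a small absolute constant $\eta$. Divide $I$ successively into intervals with $\ell(I_j)=\eta$, allowing $\ell\le\eta$ on the last one. If $\mu_0$ is small, (6.3) bounds their number by a constant $J(E_1)$. On each interval, (2.1), (6.2) and conservation of energy give
$$\|Z\|_{Y(I_j)}\le C(E_1)+C\eta\|Z\|_{Y(I_j)}.$$
Absorbing the last term and summing, we get $\|Z\|_{Y(I)}\le C'(E_1)J(E_1)$. This bound is independent of $R$, so we take it as the value of $R$. ∎

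**Corollary 6.2.** If $E(u)\le E_1$ and $\limsup_{t\to\infty}\|u(t)\|_{L^4+L^\infty}<\varepsilon_1$, then $Z\in X([T,\infty))$ for large $T$, and $u$ scatters.

*Proof.* The first assertion follows from Proposition 6.1 and (5.6). Since $Y\subset V^2$, the profile of $Z$ converges in $L^2$. Call its limit $\langle D\rangle z_+$. Linear dispersion and density give $\|Z(t)\|_{L^2+L^3}\to0$, and hence $\|g(t)\|_{L^2+L^3}\to0$. By (5.7), both the error in (5.3) and $U|u|^2$ tend to zero in $L^2$. Together with (1.3), this proves (1.4). ∎

## 7. Proofs of the main theorems

If $u$ scatters, then (1.2), Sobolev embedding and linear dispersion give
$$\|u(t)\|_6+\|g(t)\|_{L^2+L^3}\to0. \tag{7.1}$$
Also, separating the sets $|u|\le1$ and $|u|>1$ shows that, for every $u\in\mathcal E$,
$$\|q\|_3\lesssim\|q\|_2^{1/2}\|u\|_6^{1/2}+\|u\|_6^2. \tag{7.2}$$

### Proof of Theorem 1.2

By (7.1) and (7.2), assertion 1 implies assertion 2, which implies assertion 3.

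Suppose that no $\varepsilon(E_1)$ makes assertion 3 imply assertion 1. By Corollary 6.2 and time translation, there are solutions $u_n$ with
$$E(u_n)\le E_1,\qquad\sup_{|t|\le1}\|q_n(t)\|_3\to0,\qquad\|u_n(0)\|_{L^4+L^\infty}\ge\varepsilon_1/2.$$
If every sequence of spatial translates of $u_n(0)$ tended weakly to zero, then $Pu_n(0)\to0$ in $L^\infty$. Lions's vanishing lemma would also give $(1-P)u_n(0)\to0$ in $L^4$. Thus, after translation and extraction, $u_n(0)$ has a nonzero weak limit.

The sequence $u_n$ is bounded in $L^\infty\dot H^1$, and $\partial_tu_n$ is bounded in $L^\infty H^{-1}$. A subsequence therefore converges in $C([-1,1];L^2_{\rm loc})$ to some $u\in L^\infty\dot H^1$ with $u(0)\ne0$. The function $\psi=1+u$ has modulus $1$.

Passing to the limit in the continuity equation gives $\nabla\cdot j=0$. Since $\nabla\psi=ij\psi$, we also have
$$\partial_kj_l-\partial_lj_k=2\operatorname{Im}(\partial_k\bar\psi\,\partial_l\psi)=0.$$
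An $L^2$ vector field with zero divergence and zero curl vanishes. Thus $u(t)=0$ for almost every $t$, and by continuity for every $t$. This is a contradiction. ∎

### Proof of Theorem 1.3

Let $u$ scatter. We first show that there are $T$, $\delta>0$ and $C$ such that, for every solution $\tilde u$ and every $t_0\ge T$,
$$\operatorname{dist}(u(t_0),\tilde u(t_0))<\delta\quad\Longrightarrow\quad\sup_{t\ge T}\operatorname{dist}(u(t),\tilde u(t))\le C\operatorname{dist}(u(t_0),\tilde u(t_0)). \tag{7.3}$$

By (7.1) and Corollary 6.2, $Z\in X([T,\infty))$ for large $T$. For almost every $\xi$, the $2$-variation of its profile on $[T,\infty)$ tends to zero as $T\to\infty$. Fix a small $\eta>0$. By dominated convergence and density, we can write, for all large $T$,
$$Z=F+W,\qquad\|W\|_{X([T,\infty))}\le\eta,$$
where $F$ is a fixed free wave with $\hat F(0)\in C_c^\infty(\mathbb R^3\setminus\{0\})$.

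For the multipliers occurring in $B$, we have $\|mF(t)\|_\infty=O(t^{-3/2})$. Increasing $T$, we may therefore assume that on $[T,\infty)$
$$\|mF\|_{L^1L^\infty}+\|u\|_{L^\infty L^6}+\|g\|_{L^\infty(L^2+L^3)}+\|g\|_S+\|Z\|_S\le\eta.$$

Let $I\subset[T,\infty)$ be a compact interval containing $t_0$. Suppose that $\operatorname{dist}(u,\tilde u)\le\eta$ on $I$, and that $d_I:=\|\tilde Z-Z\|_{X(I)}\le\eta$. Subtract the identities (5.4) for the two solutions, and write
$$\tilde u\tilde g-ug=\tilde u(\tilde g-g)+(\tilde u-u)g.$$
By (5.7) and $\|\tilde u-u\|_6\lesssim\|\tilde g-g\|_2$,
$$\operatorname{dist}(u(t),\tilde u(t))\sim\|\tilde Z(t)-Z(t)\|_2\quad(t\in I),\qquad\|\tilde g-g\|_{S(I)}\lesssim d_I.$$

Now subtract the equations (5.8). Estimate the quadratic terms containing $F$ in $L^1L^2$, and the other quadratic terms by Proposition 4.1. Use the difference versions of (5.9) and (5.6) for the cubic terms and for the second part of the $X$ norm. This gives
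$$d_I\lesssim\operatorname{dist}(u(t_0),\tilde u(t_0))+\eta\,d_I.$$
For $\eta$ small, absorption and continuity in the endpoints of $I$ prove (7.3).

If $\tilde u(0)$ is close to $u(0)$, then $\tilde u(T)$ is close to $u(T)$. By (7.3) and (7.1), $\limsup_{t\to\infty}\|\tilde u(t)\|_6$ is small. Corollary 6.2 shows that $\tilde u$ scatters. Hence $\mathcal S$ is open.

For any two scattering solutions, (1.2) implies
$$\lim_{t\to\infty}\operatorname{dist}(u(t),\tilde u(t))=\|z_+-\tilde z_+\|_{H^1}.$$
Taking $t_0=T$ in (7.3), and using the Lipschitz continuity of the flow on $[0,T]$, shows that $u(0)\mapsto z_+$ is locally Lipschitz. Letting $t_0\to\infty$ instead shows that
$$\|z_+-\tilde z_+\|_{H^1}<\delta\quad\Longrightarrow\quad\operatorname{dist}(u(0),\tilde u(0))\lesssim_u\|z_+-\tilde z_+\|_{H^1}.$$
Thus the map is injective and has a locally Lipschitz inverse. It is surjective by [GNT2, Theorem 1.2], which provides a solution satisfying (1.4) for every $z_+\in H^1$. ∎

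### Proof of Theorem 1.1

If $E(u)\le1$, then (7.2) gives $\sup_t\|q(t)\|_3\lesssim E(u)^{1/2}$. By Theorem 1.2, every solution of sufficiently small energy scatters. Since $E(u)=\|z_+\|_{H^1}^2$, the homeomorphism of Theorem 1.3 maps the stated balls onto each other. ∎
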